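\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\renewcommand{\d}{\mathrm{d}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbE}{{\mathbb E}}
\newcommand{\E}{{\mathrm e}}
\newcommand{\iC}{{\mathrm i}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\eb}{\mathbf{e}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\Nb}{\mathbf{N}}
\newcommand{\Xb}{\mathbf{X}}
\newcommand{\Yb}{\mathbf{Y}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title[Flat Umbilics and Weingarten Spheres]
      {Flat Umbilics\\ and the symmetry of\\ Smooth Weingarten Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A smooth immersed sphere in~$\bbE^3$ is shown to be round if its
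curvature diagram does not approach the diagonal with slope
$3,5,7,\ldots$ or a reciprocal of one of these, and if any horizontal
or vertical approach takes place at a H\"older rate. This extends
theorems of Bryant and of G\'alvez, Mira and Tassi. No ellipticity
is assumed, and neither hypothesis can be dropped.

It is then shown that a smooth immersed sphere whose mean and Gauss
curvatures satisfy any nontrivial polynomial or real analytic relation
is a surface of revolution. Voss reached this conclusion for
surfaces that are themselves real analytic.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\setcounter{theorem}{-1}

\section{Introduction}\label{sec: intro}

There are two classical kinds of theorem about a Weingarten sphere
in~$\bbE^3$. The first kind says that the sphere is round if the
relation is elliptic at the umbilics. It goes back to
Hopf~\cite{Hopf51,HopfBook}, Hartman and Wintner~\cite{HW}, and
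Chern~\cite{Chern}. Bryant~\cite{Bryant} used a holomorphic quadratic
form to prove such a theorem for $H=f(H^2{-}K)$, with $f$ smooth on an
open interval containing~$[0,\infty)$. G\'alvez and Mira~\cite{GM}
treated general elliptic relations. G\'alvez, Mira and
Tassi~\cite{GMT} then showed that it is enough for the curvature
diagram, the set of pairs $(\kappa_1,\kappa_2)$ of principal
curvatures, to meet the diagonal within wedges of negative slope.
The second kind is Voss' Theorem~\cite{Voss}, which says that a
\emph{real analytic} Weingarten sphere is a surface of revolution,
whatever the relation may be.

We prove a theorem of each kind for $C^\infty$ immersions, without
ellipticity. Theorem~\ref{thm: round} allows the diagram to approach
the diagonal with any set of slopes that omits $3,5,7,\ldots$ and their
reciprocals, subject to a H\"older condition at the slopes $0$
and~$\infty$. In particular, a sphere with $H=f(H^2{-}K)$ is round
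whenever
$$
f(x)=f(0)+b\sqrt{x}+O(x^{1/2+\alpha})\quad\text{as $x\to0$},
\qquad \alpha>0,\qquad |b|\ne 2,\tfrac32,\tfrac43,\ldots .
$$
Bryant's theorem falls under the case~$b=0$, and~\cite{GMT}
covers~$|b|<1$. Every excluded value of~$b$ occurs on a non-round
sphere. Theorem~\ref{thm: rot} applies to the excluded slopes as well.
It implies that a smooth sphere satisfying \emph{any} nontrivial real
analytic relation $R(H,K)=0$ is a surface of revolution. The curve
$R=0$ may be singular, and the equation may change type.

The closest earlier work in the non-elliptic case is that of
Cheng~\cite{Cheng}. He shows that, if the diagram of a smooth surface
has a single tangent line at an umbilic, then its slope is $-1$, $0$,
$\infty$, or one of the excluded slopes. Together with~\cite{GMT},
this already accounts for Corollaries~\ref{cor: f} and~\ref{cor: W}
below when the slope is finite and nonzero. He also shows that a
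compact surface with $\kappa_2=c\,\kappa_1^3$ is an ellipsoid of
revolution. That result needs only four derivatives (two do not
suffice~\cite{FM}) and no assumption on the genus, so it is not
contained in ours. Our proof of Theorem~\ref{thm: rot} shares its
outline with his: find an umbilic with a radial leading term, prove
symmetry near it by an energy estimate, and continue the symmetry
outwards.

Two new steps are needed for general relations. The first is to rule
out infinite order contact with a plane or sphere when the slope is $0$
or~$\infty$. This cannot be done locally, as a cylinder over a curve
with a flat point shows; we give a global argument in
Proposition~\ref{prop: noflat}. The second is to continue the symmetry
across circles on which the equation degenerates
(Propositions~\ref{prop: continue} and~\ref{prop: finite}).

\section{Notation and Hessian coordinates for surfaces in~$\bbE^3$}
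\label{sec: notation}

Throughout, $M$ is a connected oriented surface, smooth means
$C^\infty$, and $\xb:M\to\bbE^3$ is a smooth immersion with unit
normal~$\Nb$ and shape operator~$A$, so that $\d\Nb=-\d\xb\circ A$.
We put $H=\frac12\operatorname{tr}A$ and $K=\det A$. A function or
tensor is \emph{flat} at a point if its Taylor series vanishes there.

Let $p$ be an umbilic, with $A(p)=cI$. Set $S=A-cI$, and label the
eigenvalues of~$S$ so that $|\lambda_2|\le|\lambda_1|=|S|$. Where
$S\ne0$, let $\mu=\lambda_2/\lambda_1\in[-1,1]$. The \emph{slopes}
at~$p$ are the limits of~$\mu$ along sequences tending to~$p$. (Thus a
slope of the diagram is identified with its reciprocal.) The slopes
$\frac13,\frac15,\frac17,\ldots$ will be called \emph{exceptional}.
We call $p$ a \emph{flat umbilic} if $S$ is flat at~$p$. We call it
\emph{tame} if there is an $\alpha\in(0,1]$ such that, at each point
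near~$p$ with $S\neq 0$,
\be\label{eq: tame}
\text{either}\qquad |\mu|\ge\alpha
\qquad\text{or}\qquad |\mu|\le|S|^\alpha .
\ee
An umbilic at which $0$ is not a slope is automatically tame. Finally,
$p$ is \emph{parabolic} if $|\det S|\le|S|^{2+\alpha}$ near~$p$ for
some $\alpha\in(0,1]$.

A \emph{cross} is an unordered pair of orthogonal tangent lines. The
principal directions form a cross field off the umbilic locus. Let
$h_{ij}$ be the components of~$A$ in an orthonormal frame and put
$z=\frac12(h_{11}-h_{22})-\iC h_{12}$. The index of an isolated umbilic
is $-\frac12\deg(z/|z|)$ if the frame is smooth there
(see~\cite[\S1]{Bryant}), and hence is $1-\frac12\deg(z/|z|)$ if the
frame is that of polar coordinates. A cross field is a unit section of
the fourth power of the complex line bundle~$TM$, so the index theorem
holds in the following form.

\begin{theorem}[Poincar\'e--Hopf]\label{thm: PH}
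If $M$ is compact, the indices of a continuous cross field defined
off a finite subset of~$M$ add up to~$\chi(M)$.
\end{theorem}

We shall use coordinates in which $S$ is essentially a Hessian. Choose
axes with $\Nb(p)=(0,0,1)$, and let $\Yb=\Nb+c\,\xb$, so that
$\d\Yb=-\d\xb\circ S$. If $c=0$, put the origin at~$\xb(p)$, write the
surface as a graph $\bigl(x,y,u(x,y)\bigr)$, and set~$k=0$. If $c\ne0$,
choose the origin so that $\Yb(p)=0$; it lies on the normal line at~$p$.
Where $\Nb$ is a local diffeomorphism, define coordinates by
$\Nb=\nb/|\nb|$, with
$$
\nb=(x,y,1),\quad k=0,
\qquad\text{or}\qquad
\nb=(x,\sin y,\cos y),\quad k=1,
$$
and let $u=\Yb\cdot\nb$. In all three cases,
\be\label{eq: B}
B:=\begin{pmatrix}u_{xx}&u_{xy}\\ u_{xy}&u_{yy}+k(u-xu_x)\end{pmatrix}
=GS,
\ee
where $G$ is a smooth invertible matrix. For $c=0$, this is the formula
for the second fundamental form of a graph. For $c\ne0$, we have
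$\nb\cdot\d\Yb=0$, so $u_i=\Yb\cdot\nb_i$ and
$B_{ij}=\nb_i\cdot\Yb_j=|\nb|\,\langle A\partial_i,S\partial_j\rangle$.
At $p=(0,0)$, both $G$ and the metric are multiples of the identity,
and the $2$-jet of~$u$ vanishes.

We take $k=0$, so that $B=D^2u$, except in
Proposition~\ref{prop: noflat}. If $p$ is not flat, the Taylor series
of~$u$ begins with a homogeneous polynomial $P\ne0$ of degree~$n\ge3$.
We call $p$ a \emph{pole} if $P$ is a constant multiple of
$(x^2+y^2)^{n/2}$.

Three standard facts will be needed.

First, a nonconstant $C^1$ map $F$ of a disk into~$\bbR^2$ with
$|DF|^2\le C\det DF$ has $\det DF>0$ almost everywhere. It is a
holomorphic function of a quasiconformal homeomorphism, whose inverse
is locally H\"older continuous (see~\cite[Chapters 3 and~5]{AIM}). In
particular, $F-F(q)$ cannot vanish to infinite order at~$q$.

Second, if a smooth function on all of~$\bbR^2$ has vanishing Hessian
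determinant, then its graph is a cylinder, so its Hessian annihilates a
fixed nonzero vector (Hartman and Nirenberg~\cite{HN}).

Third, on an interval of length~$l$, Taylor's formula gives, for $n<N$,
\be\label{eq: interp}
\sup|f^{(n)}|\le C_N\,l^{-n}\bigl(\sup|f|+l^N\sup|f^{(N)}|\bigr).
\ee

\section{Spheres with tame umbilics}\label{sec: tame}

This section contains the roundness theorem. We begin by showing that
the two alternatives in~\eqref{eq: tame} do not mix. The use of
quasiconformal maps to exclude flatness follows~\cite{GMT}
and~\cite{Cheng}.

\begin{proposition}\label{prop: dich}
A tame umbilic~$p$ is either parabolic, or else it is not flat and
$|\det S|\ge\alpha|S|^2$ near~$p$.
\end{proposition}

\begin{proof}
Work on a small coordinate disk on which $|S|^\alpha<\alpha$ and
$\det G>0$. The set $\{B\ne0\}$ is the disjoint union of the open sets
$\Omega_\pm=\{\pm\mu\ge\alpha\}$ and
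$\Omega_0=\{|\mu|\le|S|^\alpha\}$. If $\Omega_+$ and $\Omega_-$ are
empty, then $p$ is parabolic. Otherwise, let $\Omega$ be a nonempty one
of these two, and let $\tilde B$ equal $B$ on~$\Omega$ and zero
elsewhere. Since $B=0$ on the boundary of~$\Omega$ in the disk,
$\tilde B$ is Lipschitz, and its derivative vanishes almost everywhere
off~$\Omega$. Its rows are therefore closed $1$-forms, and
$\tilde B=DF$ for a nonconstant $C^1$ map~$F$. After a reflection if
necessary, $|DF|^2\le C\det DF$. By the first fact
in~\S\ref{sec: notation}, $\Omega$ has full measure, so the other two
open sets are empty, and $B=\tilde B$ is not flat at~$p$.
\end{proof}

The next proposition is the main step. It is modelled on the behavior
of a developable surface along its rulings (cf.~\cite{HN}). Here there
are only approximate rulings, and we follow a thin strip of them.

\begin{proposition}\label{prop: noflat}
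If $M$ is compact and every umbilic is tame, then either $\xb$ is
totally umbilic or it has no flat umbilics.
\end{proposition}

\begin{proof}
Suppose not, and let $p$ be a boundary point of the closed set of flat
umbilics. Then $S=A-cI$ is flat at~$p$ but does not vanish identically
near~$p$.

\emph{Step 1: There are points $q_i\to p$ with $S(q_i)\ne0$ such that
$|S|\le2|S(q_i)|$ within distance $|S(q_i)|^{1/i}$ of~$q_i$.}
Let $g=|S|^{1/i}$ and $\omega=2^{1/i}-1$. By flatness,
$g\le\frac12\omega\operatorname{dist}(p,\cdot)$ on a closed ball
about~$p$ of some radius $r<1/i$. Take $q$ with $g(q)>0$ and
$\operatorname{dist}(p,q)<r/4$, and let $q_i$ maximize
$g-\omega\operatorname{dist}(q,\cdot)$ on the ball. Then
$$
\omega\operatorname{dist}(q,q_i)<g(q_i)
\le\tfrac12\omega\operatorname{dist}(p,q_i),
$$
so $\operatorname{dist}(p,q_i)<r/2$ and $g(q_i)<r/4$. Within distance
$g(q_i)$ of~$q_i$, maximality gives $g\le(1+\omega)g(q_i)$, as claimed.

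\emph{Step 2: Choice of coordinates.}
Along a subsequence, unit $\lambda_2$-eigenvectors at~$q_i$ converge to
some $\xi\in T_pM$. Choose the second axis of~$\bbE^3$ along~$\xi$.
Let $Z$ be the compact set on which $S$ is flat and $\Yb=\Yb(p)$. If
$c=0$, let $\Phi:M\to\bbR^2$ be given by the first two components
of~$\xb$, and let $\gamma(y)=(0,y)$ and $k=0$. If $c\ne0$, let
$\Phi=\Nb$, $\gamma(y)=(0,\sin y,\cos y)$, and $k=1$. In both cases,
$\Phi$ is a local diffeomorphism at each point of~$Z$.

Let $\ell\ge0$ be the largest number, subject to $\ell\le\pi$ if $k=1$,
such that $\gamma|_{[0,\ell]}$ lifts through~$\Phi$ to a path in~$Z$
starting at~$p$. It exists because $Z$ is compact. The lift extends to
a smooth local inverse of~$\Phi$ near the arc $\gamma([0,\ell])$. So
\eqref{eq: B} holds near a rectangle
$[-\eta,\eta]\times[-\eta,L]$, with $\eta>0$ and $L=\ell+\eta$. By
Proposition~\ref{prop: dich}, all points of~$Z$ are parabolic. Hence,
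for small~$\eta$ and some $\alpha\in(0,1]$,
\be\label{eq: par}
|\det B|\le C|B|^{2+\alpha}
\ee
on the rectangle. We will show that $B$ is flat along
$\{0\}\times[0,L]$, and that $L\le\pi$ if $k=1$. Since
$\d\Yb=-\d\xb\circ S$, this segment will then lie in~$Z$, contrary to
the choice of~$\ell$.

\emph{Step 3: The strip.}
Fix $\delta\in(0,\alpha/40]$. From now on $i$ is large, and constants
may depend on~$\delta$ but not on~$i$. Write $q_i=(x_0,y_0)$. By the
choice of~$\xi$, we have $|B\partial_y|=o(|B|)$ at~$q_i$. Changing the
sign of~$u$ if necessary, set
$$
\epsilon=u_{xx}(q_i)>0,\qquad m=\epsilon^\delta,\qquad
\sigma=u_{xy}/u_{xx}.
$$
Then $\epsilon$ is comparable to~$|S(q_i)|$, and $\epsilon$, $m$ and
$\sigma(q_i)$ tend to zero. We use \eqref{eq: interp}, with
$N>2/\delta$, in the following form, and refer to it as
\emph{interpolation}. Suppose that each derivative of~$f$ is bounded
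independently of~$i$, and that $|f|\le Q$ on an interval of length
$l\le2m$, where $Q\ge\epsilon^2$. Then $|f^{(n)}|\le C_nQ\,l^{-n}$
there.

By Step~1 and interpolation, $|\partial_x^nB|\le C_n\epsilon m^{-n}$
when $y=y_0$ and $|x-x_0|\le m$. Let $J=[x_0-m^5,x_0+m^5]$ and
$\phi(a)=u_x(a,y_0)$. On $J\times\{y_0\}$, it follows that
$$
\phi'=\epsilon\bigl(1+O(m^4)\bigr),\qquad \sigma=o(1),\qquad
\sigma_x=O(m^{-1}),\qquad \sigma_{xx}=O(m^{-2}).
$$
For $a\in J$, let $X(a,y)$ solve $X_y=-\sigma(X,y)$ with $X(a,y_0)=a$,
so that $u_x(X,y)=\phi(a)$. Let $\bar X(a,y)$ solve
$\bar X_{yy}+k\bar X=0$ with the same value and $y$-derivative as~$X$
at~$y_0$. Put $j(y)=\bar X_a(x_0,y)$. Then $j''+kj=0$ and $j(y_0)=1$,
and on $J\times[y_0,L]$ we have
\be\label{eq: model}
|\bar X|+|\bar X_y|=o(1),\qquad |j|+|j'|\le C/m,\qquad
\bar X_a=j+O(m^3).
\ee

Let $y_1\le L$ be the largest number such that, for $a\in J$ and
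$y_0\le y\le y_1$, the solution $X$ exists and
\be\label{eq: boot}
|X|\le\frac\eta2,\qquad
\frac12\le\frac{j\,u_{xx}}{\epsilon}\le2,\qquad
|B|\le\epsilon m^{-3},\qquad j\ge m^2
\ee
at $(X,y)$. These inequalities are strict at~$y_0$, so $y_1>y_0$. For
$y_0\le y\le y_1$, the derivative $X_a=\phi'/u_{xx}$ is comparable
to~$j$. The horizontal segment $J_y=X(J,y)\times\{y\}$ therefore has
length comparable to~$jm^5$.

\emph{Step 4: The first three inequalities in \eqref{eq: boot} stay
strict up to~$y_1$.}
Let $e=\det B/u_{xx}$. From \eqref{eq: par}, \eqref{eq: model} and
\eqref{eq: boot},
$$
|e|\le C\epsilon^{1+\alpha}m^{-10}\le C\epsilon m^{30}.
$$
The partial Legendre transform $U(a,y)=\phi(a)X-u(X,y)$ satisfies
$$
U_a=\phi'X,\qquad U_y=-u_y,\qquad U_{yy}+kU=-e.
$$
Let $\bar U$ solve $\bar U_{yy}+k\bar U=0$ with the same value and
$y$-derivative as~$U$ at~$y_0$. Then $\bar U_a=\phi'\bar X$, because
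both sides have the same initial data, and
\be\label{eq: U}
|U-\bar U|+|U_y-\bar U_y|\le C\epsilon m^{30}.
\ee
Fix~$y$. By the mean value theorem, each subinterval of~$J$ of
length~$m^{15}$ contains a point where $|X-\bar X|\le Cm^{15}$. Since
$X_a$ and $\bar X_a$ are $O(1/m)$,
\be\label{eq: close}
|X-\bar X|\le Cm^{14}
\ee
on all of~$J$. In particular, $X=o(1)$.

Now take any subinterval of~$J$ of length~$m^6$. Across it, $\phi$
increases by $\epsilon m^6(1+O(m))$. By \eqref{eq: model},
\eqref{eq: close} and $j\ge m^2$, the function $X$ increases by
$jm^6(1+O(m))$. So
\be\label{eq: uxx}
u_{xx}=\frac\epsilon j\bigl(1+O(m)\bigr)
\ee
at some point of the corresponding piece of~$J_y$. Interpolation
on~$J_y$ gives $|u_{xxx}|\le C\epsilon/(j^2m^5)$. Thus \eqref{eq: uxx}
holds on the whole piece, and hence on all of~$J_y$.

Finally, $\partial_a\bar U_y=\phi'\bar X_y=O(\epsilon)$, so
by~\eqref{eq: U} the oscillation of~$u_y$ on~$J_y$ is
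$O(\epsilon m^5)$. Interpolation gives $u_{xy}=O(\epsilon/j)$. The
remaining entry of~$B$ equals $e+u_{xy}^2/u_{xx}$. Therefore
$|B|\le C\epsilon m^{-2}$.

\emph{Step 5: The last inequality in \eqref{eq: boot} is strict
at~$y_1$.}
Suppose that $j(y_1)=m^2$. By~\eqref{eq: model}, $y_1-y_0\ge m/C$.
By~\eqref{eq: close}, the point $(\bar X(x_0,y),y)$ lies in~$J_y$. So
$f(y)=u_{xx}(\bar X(x_0,y),y)$ lies between $\epsilon/(2j)$ and
$2\epsilon/j$ on~$[y_0,y_1]$. Each derivative of~$f$ is bounded
independently of~$i$, and interpolation on intervals of length~$m/C$
gives $|f'|\le C\epsilon m^{-3}$.

Let $y_2$ be the last point before~$y_1$ at which $j=8m^2$. Since
$j''+kj=0$ and $j(y_0)=1$, we have $|j|+|j'|\ge1/C$. Hence
$y_1-y_2\le Cm^2$, and
$$
\frac{\epsilon}{4m^2}\le f(y_1)-f(y_2)\le\frac{C\epsilon}{m},
$$
which is false for large~$i$.

\emph{Step 6: Conclusion.}
Steps 4 and~5 show that $y_1=L$. If $k=1$, then $j$ has a zero in every
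closed interval of length~$\pi$. So $L-y_0<\pi$, and $L\le\pi$ in the
limit. Moreover, interpolation gives
$|\partial_x^nB|\le C_n\epsilon m^{-3-7n}$ on each~$J_y$. Given~$n$,
choose $\delta<1/(3+7n)$ and let $i\to\infty$. We find
$\partial_x^nB(0,y)=0$ for $0<y\le L$. As $n$ is arbitrary, $B$ is flat
along $\{0\}\times[0,L]$. This is the contradiction announced in
Step~2.
\end{proof}

\begin{proposition}\label{prop: types}
Let $p$ be a tame umbilic that is not flat. Then one of the following
holds.
\begin{enumerate}
\item[(a)] $p$ is parabolic, and the principal cross field extends
continuously to a neighborhood of~$p$.
\item[(b)] $p$ is not parabolic, and it is an isolated umbilic of index
at most zero.
\item[(c)] $p$ has an exceptional slope. If $\d H\wedge\d K=0$
near~$p$, then $p$ is a pole.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $p$ is parabolic. Then $\det D^2P=0$, so $D^2P$
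annihilates a fixed vector $\xi\ne0$. We claim that
$|B(q)\xi|=o(|B(q)|)$ as $q\to p$ with $B(q)\ne0$. It is enough to
prove this along a subsequence of any given sequence~$q_i$, and we pass
to subsequences freely.

Let $T_{i,d}$, for $0\le d\le n-2$, be the homogeneous term of
degree~$d$ in the Taylor series of~$B$ at~$q_i$, with the supremum norm
on the unit disk. Call $d$ \emph{good} if
$|T_{i,d}\,\xi|=o(|T_{i,d}|)$ and there are positive $r_i\to0$ for
which $r_i^d|T_{i,d}|$ is the largest of the numbers $r_i^l|T_{i,l}|$.
Then $n-2$ is good, because $T_{i,n-2}\to D^2P$ and the lower terms
tend to zero.

Suppose that $d>0$ is good. Since $T_{i,0}\neq0$, we may decrease~$r_i$
until the maximum is first attained by some $d'<d$ as well. Divide
$B(q_i+r_i\,\cdot\,)$ by this maximum, which is at least $r_i^{n-2}/C$.
The Taylor remainder tends to zero, so the limit is the Hessian of a
polynomial. Its determinant vanishes because $p$ is parabolic, so it
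annihilates a fixed nonzero vector. Its part of degree~$d$ is nonzero
and annihilates~$\xi$, so that vector is a multiple of~$\xi$. Its part
of degree~$d'$ is also nonzero, and it follows that $d'$ is good. By
induction $0$ is good, which is the claim.

By~\eqref{eq: B}, $|S\xi|=o(|S|)$, so the principal cross has a limit
at~$p$. Near~$p$, every umbilic is a zero of~$S$, is parabolic, and is
not flat. So the non-umbilic points are dense there, and the cross has
a limit at every point. This proves~(a).

Suppose now that $p$ is not parabolic. By
Proposition~\ref{prop: dich}, $|\det D^2P|\ge\alpha|D^2P|^2$. As
in~\cite{GMT}, this forces $\det D^2P\ne0$ off the origin. Otherwise
$D^2P$ would vanish on a line, say $x=0$, and $P$ would vanish there to
some exact order~$d\ge3$. At $(x,1)$, the quantity $|D^2P|^2$ would
then have order $2d-4$ in~$x$, while $\det D^2P=O(x^{2d-2})$.

In a suitable smooth orthonormal frame, $S$ is a nonzero multiple
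of~$D^2P$ plus higher order terms. So the slopes at~$p$ are the values
on the unit circle of the eigenvalue ratio $\mu_P\in[-1,1]$ of~$D^2P$.
Write $P=r^ng(\theta)$. In the polar frame,
\be\label{eq: polar}
D^2P=r^{n-2}
\begin{pmatrix}n(n-1)g&(n-1)g'\\(n-1)g'&ng+g''\end{pmatrix}.
\ee

Assume that $\mu_P<1/(n-1)$ everywhere. Then $p$ is an isolated umbilic
of index $1-\frac12\deg(\zeta/|\zeta|)$, where
$$
\zeta=\tfrac12\bigl(n(n-2)g-g''\bigr)-\iC(n-1)g'.
$$
At a critical point of~$g$, the matrix \eqref{eq: polar} is diagonal,
$g\ne0$, and our assumption says that $\varkappa=g''/g$ lies outside
$[0,n^2(n-2)]$. At such a point, therefore,
$$
\operatorname{Re}\zeta\cdot\operatorname{Im}\zeta'
=\tfrac12(n-1)\,g^2\,\varkappa\bigl(\varkappa-n(n-2)\bigr)>0.
$$
So $\zeta$ crosses the real axis only counterclockwise, and its degree
is half the number of critical points of~$g$.

There are at least four of these. If $n$ is even, this holds because
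$g$ has period~$\pi$. If $n$ is odd, then $\det D^2P<0$. With only two
critical points, we could rotate so that $P>0$ for $y>0$. At a minimum
of the positive polynomial $P(x,1)$, Euler's identities would give
$$
\det D^2P=n(n-1)PP_{xx}-(n-1)^2P_x^2\ge0,
$$
a contradiction. Thus (b) holds.

In the remaining case, $\mu_P\ge1/(n-1)$ somewhere. Then $D^2P$ is
definite, say positive definite, so $g>0$ and $n$ is even. At a maximum
of~$g$, \eqref{eq: polar} gives $\mu_P\le1/(n-1)$, with equality only
if $g''=0$. By continuity, the exceptional number $1/(n-1)$ is a slope.

If $\d H\wedge\d K=0$, the lowest order terms give
$\d(\Delta P)\wedge\d(\det D^2P)=0$. By homogeneity,
$\det D^2P/(\Delta P)^2$ is constant, so $\mu_P\equiv1/(n-1)$. Near a
maximum of~$g$, the implicit function theorem puts this equation in the
form $g''=F(g,g')$, with $F$ smooth and $F(g,0)=0$. By uniqueness for
this equation, the set of maxima is open. So $g$ is constant, and $p$
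is a pole.
\end{proof}

The main theorem is now a matter of counting indices.

\begin{theorem}\label{thm: round}
Let $\xb:S^2\to\bbE^3$ be a smooth immersion whose umbilics are all
tame. If none of the numbers $\frac13,\frac15,\frac17,\ldots$ is a
slope at an umbilic, then $\xb(S^2)$ is a round sphere.
\end{theorem}

\begin{proof}
We show that, if $\xb$ has tame umbilics and is not totally umbilic,
then some umbilic is of type~(c). By Proposition~\ref{prop: noflat},
Proposition~\ref{prop: types} applies to every umbilic. Suppose that
only types (a) and~(b) occur. The parabolic umbilics are open in the
compact umbilic locus. Those of type~(b) therefore form a compact
discrete set, which is finite. The principal cross field extends
continuously to the complement of this set, and none of its indices is
positive. Since $\chi(S^2)=2$, this contradicts Theorem~\ref{thm: PH}.
\end{proof}

\begin{corollary}\label{cor: f}
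Let $\xb:S^2\to\bbE^3$ be a smooth immersion with $H=f(H^2-K)$, where
$f:[0,\infty)\to\bbR$ is any function such that
$f(x)=f(0)+b\sqrt x+O(x^{1/2+\alpha})$ as $x\to0$, for some $\alpha>0$.
If $|b|\ne1+1/l$ for all integers $l\ge1$, then $\xb(S^2)$ is a round
sphere.
\end{corollary}

\begin{proof}
Every umbilic has $c=f(0)$. With $r=\sqrt{H^2-K}$, the eigenvalues
of~$S$ are $(b\pm1)r+O(r^{1+2\alpha})$. The only possible slope is
$(|b|-1)/(|b|+1)$, and this equals $1/(2l+1)$ only when $|b|=1+1/l$. If
the slope is zero, then $\mu=O(|S|^{2\alpha})$. So all umbilics are
tame.
\end{proof}

\begin{corollary}\label{cor: W}
Let the principal curvatures $\kappa_1\ge\kappa_2$ of a smooth
immersion $\xb:S^2\to\bbE^3$ satisfy $W(\kappa_1,\kappa_2)=0$, with $W$
of class $C^{1,\alpha}$ for some $\alpha>0$. At each umbilic value
$(c,c)$, suppose that $\d W\ne0$ and that the slope of the curve $W=0$
is not one of $3,5,7,\ldots$ or their reciprocals. Then $\xb(S^2)$ is a
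round sphere. In particular, this holds if $\d W\neq0$ and
$W_{\kappa_1}W_{\kappa_2}\ge0$ at the umbilic values.
\end{corollary}

\begin{proof}
Near an umbilic, the point $(\kappa_1,\kappa_2)$ is within
$O(|S|^{1+\alpha})$ of the tangent line to $W=0$. So
Theorem~\ref{thm: round} applies.
\end{proof}

Some examples show that the hypotheses are needed. Let $\rho$ be the
distance to the axis on a surface of revolution, and prescribe the
principal curvature~$\kappa_2$ along the parallels as a function
of~$\rho$. The meridian then has inclination~$\vartheta$ with
$\sin\vartheta=\rho\kappa_2$, and curvature
$\kappa_1=\d(\rho\kappa_2)/\d\rho$. If $\rho\kappa_2$ reaches~$1$ with
nonzero derivative, the surface continues smoothly by reflection in the
plane of that parallel.

First, take $\kappa_2=1\pm\epsilon\rho^{2l}$, with $\epsilon>0$ small.
This gives a non-round analytic sphere with
$H=1\pm(1+1/l)\sqrt{H^2-K}$, of the kind studied by Hopf~\cite{Hopf51}.
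So no exceptional slope can be allowed.

Second, remove from the unit sphere a cap bounded by a circle of
radius~$\frac12$. Continue the surface into $\rho<\frac12$ with
$\kappa_2=1+\psi$, where
$\psi=\Lambda\exp\bigl(-1/(\frac12-\rho)\bigr)$. For large~$\Lambda$,
the function $\rho\kappa_2$ soon reaches~$1$, and reflection gives two
spheres joined by a smooth neck. (See~\cite{GMT,FM} for related
degenerate elliptic examples.) On each half of the neck,
$\sqrt{H^2-K}=-\frac12\rho\psi'$ is strictly monotone in~$\rho$, and
$H=1-\sqrt{H^2-K}+\psi$. So $H=f(H^2-K)$ with
$f(x)=1-\sqrt x+o(\sqrt x)$. Thus tameness cannot be omitted. Attaching
a third sphere by a congruent neck, off the axis, destroys the
rotational symmetry as well.

Third, repeat this construction with $\psi=\Lambda(\frac12-\rho)^m$,
where $m\ge2$. We get a non-rotational sphere of class~$C^m$ that
satisfies a relation as in Corollary~\ref{cor: f}, with $b=-1$. It also
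satisfies a polynomial relation, since $H$ and~$K$ are polynomials
in~$\rho$ on the necks. So no finite order of differentiability
suffices in Theorem~\ref{thm: round} or in Theorem~\ref{thm: rot}
below.

\section{Weingarten relations of finite type}\label{sec: finite}

We turn to spheres that may have exceptional slopes. Let
$\mathcal D\subset\bbR^2$ be the set of pairs of principal curvatures
of~$\xb$, taken in both orders. We say that $\mathcal D$ has
\emph{finite type} if, near each of its points~$a$, it is contained in
finitely many smooth injective arcs $(k_1,k_2):[0,1]\to\bbR^2$ with
these two properties:
\begin{enumerate}
\item[(i)] the arcs start at~$a$ and are otherwise disjoint;
\item[(ii)] on each arc, each of the functions $\dot k_1$, $\dot k_2$
and $k_1-k_2$ is either identically zero or not flat at~$0$.
\end{enumerate}
Shortening the arcs, we may assume that those functions in~(ii) that
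are not identically zero have no zeros in~$(0,1]$.

Suppose that $R(H,K)=0$, where $R\not\equiv0$ is real analytic on a
connected open set containing the image of~$(H,K)$. By Puiseux's
theorem, the zero set of $R\bigl(\frac12(k_1+k_2),k_1k_2\bigr)$ is
locally a point or a finite union of analytically parametrized
half-branches. So $\mathcal D$ has finite type. The same is true if
$\mathcal D$ lies on a smooth embedded curve that has no infinite order
contact with the diagonal or with a horizontal or vertical line.

We need a uniqueness lemma that covers singular equations of both
elliptic and hyperbolic type. Its proof is a weighted energy argument
in the manner of Kato~\cite{Kato}.

\begin{lemma}\label{lem: unique}
Let $w(\tau,\theta)$ and $b(\tau,\theta)$ be smooth real functions on
$[\tau_0,\infty)\times S^1$, where $\tau_0\ge0$, and let a prime
denote~$\partial_\tau$. Suppose that $b$ is bounded and nowhere zero,
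that $|b'/b+\nu|\le C\E^{-\tau}$ for a constant $\nu\ge0$, and that,
for a constant~$c_0$,
$$
|w''-(bw_\theta)_\theta+c_0w|
\le C\E^{-\tau}\bigl(|w|+|w'|+|b|^{1/2}|w_\theta|\bigr).
$$
If $w$, $w'$ and $w_\theta$ are $O(\E^{-N\tau})$ for every~$N$, then
$w\equiv0$.
\end{lemma}

\begin{proof}
Suppose not. Increasing~$\tau_0$, we may assume that
$w(\tau_0,\cdot)\not\equiv0$. Put
$$
C_1=C+1,\qquad \lambda=\lambda_0\exp(-2C_1\E^{-\tau}),\qquad
v=w\exp\int_{\tau_0}^\tau\lambda,
$$
where $\lambda_0$ is a large constant. Then
$\lambda'=2C_1\E^{-\tau}\lambda$, and
$$
v''-(bv_\theta)_\theta+(\lambda^2+c_0)v=2\lambda v'+g,
$$
where
$|g|\le4C_1\E^{-\tau}(\lambda|v|+|v'|+|b|^{1/2}|v_\theta|)$.
With integrals taken over~$S^1$, let $T=\int v'^2$,
$I=\lambda^2\int v^2$, $Q=\int|b|v_\theta^2$, and
$$
E=\int\bigl(v'^2+(\lambda^2+c_0)v^2+bv_\theta^2\bigr).
$$
For large~$\lambda_0$, we have $E(\tau_0)>0$ and
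$|c_0|\le\lambda^2/2$. Using $2v'g\ge-\lambda v'^2-g^2/\lambda$, we
also have, for large~$\lambda_0$,
\begin{align*}
E'&=\int\bigl(4\lambda v'^2+2v'g+2\lambda\lambda'v^2+b'v_\theta^2\bigr)\\
&\ge3\lambda T+4C_1\E^{-\tau}I-C_1\E^{-\tau}(T+I+Q)-\nu\int bv_\theta^2 .
\end{align*}
If $b>0$, then $T+I+Q\le2E$, so $E'\ge-2(C_1+\nu)E$. If $b<0$, then
wherever $E\ge0$ we have $Q\le T+2I$, so $E'\ge0$. In either case $E$
stays positive and decays at most exponentially. But $\lambda$ is
bounded, so $E=O(\E^{-N\tau})$ for every~$N$, a contradiction.
\end{proof}

For the next two propositions, assume that $M$ is compact, that
$\d H\wedge\d K=0$, and that $p$ is a pole. Let $(s,\theta)$ be polar
coordinates on~$T_pM$, and put $\Xb=\xb\circ\exp_p$ and
$\rho=|\Xb_\theta|$. The induced metric is $\d s^2+\rho^2\d\theta^2$.
With the axes of~\S\ref{sec: notation} and $\eb=\Nb(p)$, let
$V(\xb)=\eb\times\xb$ be the field of rotation about the normal line
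at~$p$. Let $w=V\cdot\Nb$.

Call $s_0\geq0$ \emph{admissible} if $\Xb_\theta=V(\Xb)$ and $\rho>0$
for $0<s\le s_0$. In that range, $\Xb$ is a surface of revolution. Its
principal curvatures $\kappa_1(s)$ and $\kappa_2(s)$, along the
meridians and the parallels respectively, satisfy
\be\label{eq: rot}
\rho\kappa_2'=\rho'(\kappa_1-\kappa_2),\qquad
\rho'^2+\rho^2\kappa_2^2=1,\qquad
\rho''=-\kappa_1\kappa_2\,\rho .
\ee

\begin{proposition}\label{prop: continue}
Suppose that $s_0=0$, or that $s_0>0$ is admissible and neither
$\kappa_1'$ nor $\kappa_2'$ is flat at~$s_0$. Then some number larger
than~$s_0$ is admissible.
\end{proposition}

\begin{proof}
We first find an equation for~$w$. Let $V^T$ be the tangential part
of~$V$. Rotations preserve the principal curvatures. So, off the
umbilics, the formula for their first variation gives
$w_{;ii}+\kappa_i^2w+\d\kappa_i(V^T)=0$, where $w_{;ij}$ is the
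covariant Hessian in a principal frame. Wherever
$\d\kappa_1=\beta\,\d\kappa_2$, it follows that
\be\label{eq: jacobi}
w_{;11}+\kappa_1^2w=\beta\,(w_{;22}+\kappa_2^2w).
\ee

Put $t=s-s_0$, and let $h_{ij}$ refer to the frame
$(\partial_t,\rho^{-1}\partial_\theta)$. In the rest of the proof,
flatness and Taylor series refer to the variable~$t$ at $t=0$. We claim:
\begin{quote}
$(*)$\quad $w$ and $h_{12}$ are flat, and the Taylor series of $\rho$,
$h_{11}$ and $h_{22}$ do not depend on~$\theta$.
\end{quote}
This is clear if $s_0>0$. If $s_0=0$, then, because $p$ is a pole,
$(h_{ij}-c\,\delta_{ij})/t^{n-2}$ is smooth in~$(t,\theta)$ and equals
a nonzero constant times $\operatorname{diag}(n-1,1)$ at~$t=0$. So
\eqref{eq: jacobi} holds for small $t>0$, with $\beta=n-1+O(t)$, and
the principal frame is within~$O(t)$ of the polar frame.

In the coordinates of~\S\ref{sec: notation}, $w$ is a nonvanishing
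multiple of $xu_y-yu_x$. For a graph this is immediate, and for $c\ne0$
we have $xu_y-yu_x=\Yb\cdot(\eb\times\nb)=-c|\nb|w$. Since $P$ is
radial, $w=O(t^{n+1})$. If $w$ had a leading term $t^dg(\theta)$, then
\eqref{eq: jacobi} would give $(n-1)g''=d(d-n)g$. As $d>n$, this has no
nonzero periodic solution. So $w$ is flat. The height function over the
tangent plane at~$p$ then has a flat angular derivative, and so it
differs from its rotational average by a flat function. Thus $\xb$ has
infinite order contact at~$p$ with a smooth surface of revolution,
which proves~$(*)$.

In both cases, $h_{11}-h_{22}$ is not flat; for $s_0>0$, this follows
from~\eqref{eq: rot}. So there are no umbilics for small $t>0$, the
principal frame differs from the polar frame by a flat angle, and
$\kappa_i-h_{ii}$ is flat. Hence \eqref{eq: jacobi} holds with
$\beta=\partial_t\kappa_1/\partial_t\kappa_2$, which is an integer
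power of~$t$ times a smooth nonvanishing function. Let $D=t\partial_t$.
After multiplication by~$t^2$, \eqref{eq: jacobi} becomes
\be\label{eq: fuchs}
D^2w+a\,Dw-b\,w_{\theta\theta}+e\,w=\mathcal Fw,
\ee
where $\mathcal F$ is a second order operator with flat coefficients,
and
$$
a=-1-t\beta\rho_t/\rho,\qquad b=t^2\beta/\rho^2,\qquad
e=t^2(\kappa_1^2-\beta\kappa_2^2).
$$

These three coefficients are smooth up to $t=0$. This is clear if
$s_0=0$. If $s_0>0$, then \eqref{eq: rot} gives the identity of formal
Laurent series
$$
\beta\,\frac{\rho'}{\rho}=\frac{\kappa_1'}{\kappa_1-\kappa_2}
=\frac{(\kappa_1-\kappa_2)'}{\kappa_1-\kappa_2}+\frac{\rho'}{\rho},
$$
so $\beta\rho'=O(t^{-1})$. It remains to check that $\beta=O(t^{-2})$,
and this now follows if $\rho'$ vanishes to order at most one. Suppose
that $\rho'$ vanishes to order $d\ge2$, which is finite because
$\kappa_2'$ is not flat. By~\eqref{eq: rot}, $\kappa_2(s_0)\ne0$, the
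function $\kappa_1$ has order~$d-1$, and $\kappa_2'$ has order~$d$. So
$\beta$ has order exactly~$-2$.

Thus $a$, $b$ and~$e$ have Taylor series independent of~$\theta$, and
$b$ is $t^\nu$ times a smooth nonvanishing function, with $\nu\ge0$.
Move $\mathcal Fw$ to the left of~\eqref{eq: fuchs} and divide by the
coefficient of~$D^2w$. The mixed term is then $2f\,Dw_\theta$, with $f$
flat. Remove it by taking a new angular coordinate that equals $\theta$
at $t=0$ and is constant along $\partial_t+t^{-1}f\partial_\theta$.
These operations change the other coefficients only by flat functions.
Finally, replace $w$ by $t^{a(0)/2}w$, which makes the coefficient
of~$Dw$ vanish at $t=0$. Since $b_\theta$ and the coefficient
of~$w_\theta$ are flat, we obtain, for a constant~$c_0$,
$$
|D^2w-(bw_\theta)_\theta+c_0w|
\le Ct\bigl(|w|+|Dw|+|b|^{1/2}|w_\theta|\bigr),
\qquad \frac{Db}{b}=\nu+O(t).
$$
Lemma~\ref{lem: unique}, with $\tau=-\log t$, shows that $w=0$ for
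small $t\ge0$.

So $\Xb$ is an immersion tangent to~$V$ on a disk of radius larger
than~$s_0$. There $V$ pulls back to a Killing field. Along each radial
geodesic, this field and $\partial_\theta$ are Jacobi fields with the
same initial data, so they are equal.
\end{proof}

\begin{proposition}\label{prop: finite}
If $\mathcal D$ has finite type and $s_0>0$ is admissible, then neither
$\kappa_1'$ nor $\kappa_2'$ is flat at any point of~$[0,s_0]$.
\end{proposition}

\begin{proof}
Neither is flat at~$0$, because $p$ is a pole. Suppose that $s_1>0$ is
the first point at which one of them is flat. Write
$\kappa=(\kappa_1,\kappa_2)$ and $a=\kappa(s_1)$. The solutions of
$\kappa(s)=a$ in $(0,s_1)$ are isolated. So either there are none just
to the left of~$s_1$, or those near~$s_1$ form a sequence increasing
to~$s_1$. In the first case, let $J$ be a short open interval ending
at~$s_1$. In the second, let $J$ be any interval between consecutive
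terms close to~$s_1$.

On~$J$, the point $\kappa(s)$ stays on one of the arcs from~$a$. Its
parameter $\tau(s)>0$ tends to zero at the right end of~$J$, and at
both ends in the second case. By~\eqref{eq: rot} and the choice
of~$s_1$, none of $\dot k_1$, $\dot k_2$, $k_1-k_2$ vanishes
identically on this arc, and
$$
\d\log\rho=\frac{\dot k_2}{k_1-k_2}\,\d\tau .
$$
The coefficient is an integer power of~$\tau$ times a smooth
nonvanishing function. The exponent is not negative, because $\log\rho$
is bounded on~$J$. In the second case, it follows that $\rho$ has the
same value at the two ends of every such~$J$, and by continuity this
value is~$\rho(s_1)$. In both cases, then, $\rho=r(\tau)$ on~$J$, where
$$
r(\tau)=\rho(s_1)\exp\int_0^\tau\frac{\dot k_2}{k_1-k_2}
$$
is a smooth positive function that depends only on the arc.

The derivative of~$rk_2$ is $rk_1\dot k_2/(k_1-k_2)$, which is not flat
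at~$0$. So $1-r^2k_2^2$ is not flat there. By~\eqref{eq: rot},
$$
(\kappa_2')^2=r^{-2}\,(1-r^2k_2^2)\,(k_1-k_2)^2,
$$
and this is comparable to a power of~$\tau$ for small~$\tau$. There are
only finitely many arcs, so $\kappa_2'\ne0$ on~$J$ when $J$ is close
enough to~$s_1$. Rolle's theorem now excludes the second case.

In the first case, $|\kappa_2'|$ is comparable to
$|\kappa_2-a_2|^\gamma$ for some $\gamma\ge0$. Since $\kappa_2$
reaches~$a_2$ at~$s_1$, we must have $\gamma<1$, and $|\kappa_2-a_2|$
is comparable to $(s_1-s)^{1/(1-\gamma)}$. Then $\tau$ and
$|\kappa_1-a_1|$ are also comparable to positive powers of $s_1-s$. So
neither $\kappa_1'$ nor $\kappa_2'$ is flat at~$s_1$, a contradiction.
\end{proof}

\begin{theorem}\label{thm: rot}
Let $\xb:S^2\to\bbE^3$ be a smooth immersion whose curvature diagram
has finite type. Then $\xb(S^2)$ is a surface of revolution. In
particular, this holds if $R(H,K)=0$, where $R\not\equiv0$ is a
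polynomial, or a real analytic function on a connected open set
containing the image of~$(H,K)$.
\end{theorem}

\begin{proof}
We may assume that $\xb$ is not totally umbilic. The image of~$(H,K)$
has measure zero, so $\d H\wedge\d K=0$. Consider one of the arcs that
start at an umbilic value~$(c,c)$. At least one of $k_1-c$ and $k_2-c$
vanishes to finite order at~$0$. If the two orders agree, then $|\mu|$
has a positive limit along the arc. If they differ, then $|\mu|$ is
bounded by a positive power of~$|S|$ near~$(c,c)$. So every umbilic is
tame. By the proof of Theorem~\ref{thm: round}, some umbilic~$p$ is of
type~(c), and it is a pole.

Let $s_*$ be the supremum of the admissible numbers. It is positive by
Proposition~\ref{prop: continue}. It is finite, since otherwise
$\exp_p:T_pS^2\to S^2$ would have no critical points and would be a
covering map. By Propositions~\ref{prop: continue}
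and~\ref{prop: finite}, $s_*$ is not admissible. Since
$\Xb_\theta=V(\Xb)$ for $s\le s_*$ by continuity, $\rho$ must vanish on
the circle $s=s_*$. Thus every geodesic from~$p$ has a conjugate point
at distance~$s_*$, and does not minimize beyond it. So $\exp_p$ maps
the disk $s\le s_*$ onto~$S^2$, and $\xb(S^2)$ is obtained by rotating
the curve $\Xb(s,0)$, $0\le s\le s_*$, about the normal line at~$p$.
\end{proof}

\begin{remark}
Without finite type, the same argument shows that a non-round smooth
sphere with $\d H\wedge\d K=0$ and tame umbilics has a pole, and is a
surface of revolution near it. The symmetry persists outwards until it
covers the sphere or meets a parallel on which a principal curvature is
constant to infinite order. The second example in~\S\ref{sec: tame}
shows that $\d H\wedge\d K=0$ alone does not force global symmetry. We
do not know whether Theorem~\ref{thm: rot} holds for every smooth
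relation $W(\kappa_1,\kappa_2)=0$ with $\d W\ne0$.
\end{remark}

\end{document}
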